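\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eu}{\mathbf{h}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
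\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}

\begin{document}

\title[Weight Functions for Complex Reflection Groups]{Weight Functions and Signatures for Rational Cherednik Algebras of Complex Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weight function for the contravariant form on the standard modules of the rational Cherednik algebra of any finite complex reflection group $W$. This extends the Dunkl weight function, which Shelley-Abrahamson constructed for Coxeter groups. The new weight is a matrix of distributions with Gaussian decay on $\h/W$. It is holomorphic in the parameter, and it is a positive measure exactly when the irreducible quotient is unitary. Using it, we show that every Bezrukavnikov-Etingof restriction functor acts on contravariant forms, preserving nondegeneracy and positivity. We deduce a formula for the asymptotic signature of every irreducible module in category $\Oc$, of any support. We also prove Stoica's conjecture that restriction preserves unitarity, and Shelley-Abrahamson's conjectures that the KZ functor respects Jantzen filtrations and their signs. His conjecture on the local form of the weight function is false.
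\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W$ be a finite complex reflection group acting on a Hermitian space $\h$ of dimension $l$. Etingof and Ginzburg \cite{EG} attached to it the rational Cherednik algebras $H_c(W,\h)$, where $c$ runs over a complex vector space $\p$. The category $\Oc_c$ of \cite{GGOR} contains a standard module $\Delta_c(\lambda)=\C[\h]\otimes\lambda$ and a simple module $L_c(\lambda)$ for each $\lambda\in\Irr(W)$. For real $c$, the standard module carries a contravariant Hermitian form $\beta_{c,\lambda}$, whose nondegenerate quotient is $L_c(\lambda)$. One would like to know when this form is positive \cite{ES} and, more generally, its signature in each degree. The first invariant to compute is the \emph{asymptotic signature} $a_{c,\lambda}$, the limiting ratio of signature to dimension in degrees at most $n$.

For Coxeter groups, Shelley-Abrahamson \cite[Theorem 4.3.1]{SA} proved that a Gaussian modification of $\beta_{c,\lambda}$ is given by integration against a tempered distribution $K_{c,\lambda}$ on the real reflection representation, holomorphic in $c$. Dunkl \cite{D} had treated dihedral groups for small $c$, and Etingof \cite{E} the trivial representation. When $L_c(\lambda)$ has full support, \cite[Theorem 5.0.1]{SA} then identifies $a_{c,\lambda}$ with the normalized signature of an invariant form on the Hecke algebra module $KZ(L_c(\lambda))$. In type $A$ this is due to Venkateswaran \cite{Ve}. The construction of $K_{c,\lambda}$ needs a real form of $\h$ and an $\mathfrak{sl}_2$-triple in the algebra, and a general $W$ provides neither. Complex reflection groups, modules of proper support and Jantzen filtrations are left open in \cite[Section 6]{SA}.

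Our main theorem removes the Coxeter hypothesis. We represent $\beta_{c,\lambda}$ itself, and we integrate over $\h/W$, in the spirit of the Bargmann model of Fock space. As $\Delta_c(\lambda)$ is free of finite rank over $\C[\h/W]$, the weight is a square matrix of distributions.

\begin{theorem*}
Let $W$ be any finite complex reflection group and let $\lambda\in\Irr(W)$. There is a family $\K_{c,\lambda}$ of matrix-valued distributions on $\h/W$ with Gaussian decay, holomorphic in $c\in\p$, such that
$$\beta_{c,\lambda}(P,Q)=\int_{\h/W}\K_{c,\lambda}(P,Q)\qquad\text{for all }P,Q\in\C[\h]\otimes\lambda .$$
It is the only such solution of the equations in Definition \ref{def:weight}. Its support is the image of $\Supp L_c(\lambda)$. For real $c$, the module $L_c(\lambda)$ is unitary if and only if every $\K_{c,\lambda}(P,P)$ is a positive measure.
\end{theorem*}

In fact every contravariant pairing in category $\Oc$ has a unique weight (Theorem \ref{thm:weight}). Away from the discriminant, $\K_{c,\lambda}(P,Q)$ is the direct image of the density
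$$\pi^{-l}\sum_{g\in W}\Psi_g(z)\,Q(z)^\dagger\,\Phi_z\,(g^{-1}P)(z).$$
Here the scalar functions $\Psi_g$ do not depend on $\lambda$, and $\Phi$ is a braid group invariant form. This gives the relation between $\Phi$ and $\beta_{c,\lambda}$ sought in \cite[Section 6.1]{SA}. For Coxeter groups the Dunkl weight function is recovered by a scaling limit: $K_{c,\lambda}=(2\pi)^{-l/2}\Phi$ at regular real points (Proposition \ref{prop:coxeter}).

The decay of the weight gives access to all the restriction functors $\Res_b$ of Bezrukavnikov and Etingof \cite{BE}.

\begin{theorem*}
Let $W$ be any finite complex reflection group, let $c$ be real, and let $b\in\h$. A nondegenerate contravariant Hermitian form $\beta$ on $M\in\Oc_c$ induces one, $\beta_b$, on $\Res_bM$. It is invariant under monodromy, and it is positive if $\beta$ is. If $M=L_c(\lambda)$ and $b$ is a generic point of its support, then
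$$a_{c,\lambda}=\frac{\sign(\beta_b)}{\dim\Res_bL_c(\lambda)}.$$
\end{theorem*}

See Theorems \ref{thm:res} and \ref{thm:signature}. The positivity statement was conjectured by Stoica \cite[Section 4]{St}, who checked it for the KZ functor in type $A$. For the KZ functor it follows from \cite{SA} for Coxeter groups, and Zhao \cite{Z} studied it for $G(\ell,1,n)$ at generic parameters. Restriction is known to commute with duality as an abstract functor \cite{BE,Lo}, but this gives no information about signs. Theorem \ref{thm:jantzen} proves Conjectures 6.2.1 and 6.2.2 of \cite{SA} and extends them to all $W$. Conjecture 6.3.1 there is false. Section \ref{sec:further} gives a counterexample and explains in what sense the formula above is Conjecture 6.3.2.

Several ingredients have precedents. For $W=\mathbb{Z}/2$ and $\lambda$ trivial our weight is the Bessel measure of Sifi and Soltani \cite{SS}; Fock spaces for Coxeter groups were studied through their reproducing kernels in \cite{BO}. Pairings with values in distributions go back to Kashiwara \cite{K}. The equations for $\Psi$ are of the kind used for the Dunkl kernel by Opdam \cite{O} and by R\"osler and de Jeu \cite{RJ}. The plan of starting at small $c$ is that of \cite{SA}, but we continue in $c$ by Bernstein's method \cite{Be}. Our inversion formula is modeled on the linear amplifier of quantum optics. The eigenvalue count in Section \ref{sec:sign} is Landau's trace argument \cite{La}; it plays the role of Dyatlov's lemma \cite[Lemma 5.2.2]{SA}.

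Section \ref{sec:background} fixes notation. Section \ref{sec:weight} constructs the weight, and Section \ref{sec:res} constructs the forms $\beta_b$. Section \ref{sec:sign} treats signatures and Jantzen filtrations, and Section \ref{sec:further} returns to the conjectures of \cite{SA}.

\section{Background and Definitions}\label{sec:background}

\subsection{Rational Cherednik Algebras}

We follow the conventions of \cite{EM,SA}. The inner product $(\cdot,\cdot)$ on $\h$ is $W$-invariant and linear in the first variable. For $y\in\h$ put $x_y=(\cdot,y)\in\h^*$. Fix an orthonormal basis $y_i$, and put $x_i=x_{y_i}$. Let $S\subset W$ be the set of reflections, assumed nonempty. For $s\in S$ choose a unit vector $\alpha_s\in\h^*$ with $s\alpha_s=\lambda_s\alpha_s$, $\lambda_s\ne1$. Let $\alpha_s^\vee\perp\ker\alpha_s$ satisfy $\alpha_s(\alpha_s^\vee)=2$.

The space $\p$ consists of the conjugation invariant functions $c:S\to\C$. The algebra $H_c=H_c(W,\h)$ is the quotient of $\C W\ltimes T(\h\oplus\h^*)$ by the relations $[x,x']=[y,y']=0$ and
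$$[y,x]=x(y)-\sum_{s\in S}c_s\alpha_s(y)x(\alpha_s^\vee)s .$$
Put $\kappa_s=2c_s/(1-\lambda_s)$ and $a_s=\lambda_s\kappa_s$. For $F\in\C[\h]$ we have
\begin{equation}\label{eq:leibniz}
[y,F]=\partial_yF-\sum_s\kappa_s\alpha_s(y)\frac{F-sF}{\alpha_s}\,s .
\end{equation}
The grading element $\eu$ satisfies $[\eu,x]=x$ and $[\eu,y]=-y$. It is given by
\begin{equation}\label{eq:euler}
\begin{gathered}
\sum_ix_iy_i=\eu+C_0,\qquad \sum_iy_ix_i=\eu+C_1,\\
C_0=-\tfrac l2+\sum_s\kappa_ss,\qquad C_1=\tfrac l2+\sum_sa_ss .
\end{gathered}
\end{equation}

The category $\Oc_c$ consists of the modules that are finitely generated over $\C[\h]$ and locally nilpotent for $\h$. Such a module $M$ is the sum of finite-dimensional generalized eigenspaces $M_\theta$ of $\eu$. In particular $t^{\eu}$ is defined for $t>0$, and it grows polynomially in $t^{\pm1}$ on each vector. We write $M^{\le n}$ for the sum of the $M_\theta$ with $\re\theta\le n$.

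\subsection{Contravariant Pairings}

Put $c^\dagger(s)=\ov{c(s^{-1})}$, and call $c$ \emph{real} if $c=c^\dagger$. There is a conjugate-linear anti-isomorphism $a\mapsto a^*$ between $H_c$ and $H_{c^\dagger}$ with $y^*=x_y$, $x_y^*=y$ and $w^*=w^{-1}$. Throughout, $M\in\Oc_c$ and $N\in\Oc_{c^\dagger}$. A sesquilinear pairing $\beta:M\times N\to\C$ is \emph{contravariant} if $\beta(au,v)=\beta(u,a^*v)$ for all $a\in H_c$.

The contravariant pairings on $\Delta_c(\lambda)\times\Delta_{c^\dagger}(\lambda)$ are the multiples of one pairing $\beta_{c,\lambda}$, which extends a fixed invariant inner product on $\lambda$. It is polynomial in $c$ and descends to a nondegenerate pairing of the simple quotients. There is no nonzero contravariant pairing between standard modules with different lowest weights. For real $c$ one sets
$$a_{c,\lambda}=\lim_{n\to\infty}\frac{\sign\big(\beta_{c,\lambda}|_{L_c(\lambda)^{\le n}}\big)}{\dim L_c(\lambda)^{\le n}},$$
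where the signature is the positive index minus the negative index.

\subsection{Restriction and the KZ Functor}

A \emph{flat} is an intersection $V$ of reflection hyperplanes, with $V=\h$ allowed. Let $W'$ be its pointwise stabilizer, and let $\delta_V=\prod_{s\notin W'}\alpha_s$. By Steinberg's theorem, the points with stabilizer exactly $W'$ form the set $V^\circ=\{z\in V:\delta_V(z)\neq0\}$. For $z\in V^\circ$ let $\widehat M_z$ be the completion of $M$ at the maximal ideal $\m_z\subset\C[\h]$. The operators
$$\nabla_y=y-\sum_{s\notin W'}\kappa_s\frac{\alpha_s(y)}{\alpha_s}\,s$$
map $M$ to $\widehat M_z$ and extend by continuity. We use the following results of \cite[Sections 2 and 3]{BE}.

\begin{enumerate}
\item The operators $w\in W'$, $x-x(z)$ and $\nabla_y$ make $\widehat M_z$ an $H_c(W',\h)$-module. The vectors that are finite under its grading element $\eu_z$ form a dense submodule $R_zM=\C[V]\otimes\Res_zM$. Here $\Res_zM\in\Oc_c(W',V^\perp)$ is the part killed by all $\nabla_y$ with $y\in V$. The functor $\Res_z$ is exact.
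\item The $\nabla_y$ with $y\in V$ define flat connections on the sheaves $M/I_V^kM$ over $V^\circ$, where $I_V$ is the ideal of $V$. Parallel transport makes $\Res_zM$ a local system of $H_c(W',V^\perp)$-modules.
\item $\Supp M$ is a union of flats, and for simple $M$ its components form one $W$-orbit. We have $\Res_zM\ne0$ exactly when $z\in\Supp M$. The module $\Res_zM$ is finite-dimensional if no component of $\Supp M$ strictly contains $V$.
\end{enumerate}

We transport $R_zM$ by the identity on the factor $\C[V]$, and write $u_z\in\widehat M_z$ for the transport of a vector $u$. From $\eu=\eu_z+\nabla_z$ we get, along a ray,
\begin{equation}\label{eq:dilation}
u_{tz}=t^{-\eu}\,(t^{\eu_z}u)_z .
\end{equation}

For $V=\h$ the space $\Res_zM$ is the fiber of $M$ at $z$, and monodromy makes it the braid group module $KZ_z(M)$. Our $\nabla$ differs from the operators of \cite{BE,GGOR} by the closed one-form $\sum_{s\notin W'}\kappa_s\,d\log\alpha_s$. On pairings this twist amounts to the single-valued function $\prod_{s\notin W'}|\alpha_s|^{2\kappa_s}$. It therefore does not affect invariance under monodromy, and we ignore it.

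A \emph{flat pairing} is a family $\Phi_z$ of sesquilinear pairings between the fibers of $M$ and $N$ over $\h_{reg}=\h^\circ$ such that
\begin{gather*}
\partial_y\Phi(u,v)=\Phi(\nabla_yu,v),\qquad\bar\partial_y\Phi(u,v)=\Phi(u,\nabla_yv),\\
\Phi_{wz}(wu,wv)=\Phi_z(u,v).
\end{gather*}
It is the same thing as a braid group invariant pairing on $KZ_z(M)\times KZ_z(N)$ at one point $z$.

Finally, put $d(z,z')=\min_{w\in W}|z-wz'|$ and $\rho(z)=\min_s|\alpha_s(z)|$. The invariant $\delta=\prod_s\alpha_s^{|W|}$ cuts out the reflection hyperplanes. The letters $C$ and $m$ denote constants that may change from line to line.

\section{The Weight Function}\label{sec:weight}

\subsection{Characterization and Properties}

Write $A=\C[\h]^W=\C[f_1,\dots,f_l]$ with $f_j$ homogeneous of degree at most $D$. Let $\varpi:\h\to X=\h/W=\C^l$ be the quotient map. Let $\partial_j,\bar\partial_j$ denote the derivatives in the coordinates $f_j$. We regard functions on $X$ as invariant functions on $\h$. For smooth $\phi$ on $X$, let $|\phi|_m(z)$ be the largest absolute value at $\varpi(z)$ of a derivative of $\phi$ of order at most $m$.

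Let $\B_m$ be the Banach space of distributions $T$ on $X$ such that
$$|T(\phi)|\le C\sup_z\,(1+|z|)^me^{-|z|^2}|\phi|_m(z).$$
Such a $T$ extends to all $\phi$ whose derivatives grow polynomially, and we put $\int T=T(1)$. A family of distributions is \emph{holomorphic} if it is locally a holomorphic map to some $\B_m$.

\begin{definition}\label{def:weight}
A \emph{weight} on $M\times N$ is a sesquilinear map $\K:M\times N\to\bigcup_m\B_m$ such that, for $f,f'\in A$, $w\in W$ and $y\in\h$,
\begin{align}
\K(fu,f'v)&=f\,\ov{f'}\,\K(u,v),\qquad\K(wu,wv)=\K(u,v),\label{eq:W1}\\
\K(yu,v)&=\K(u,x_yv)+\sum_j\partial_j\K\big((\partial_yf_j)u,v\big),\label{eq:W2}\\
\K(u,yv)&=\K(x_yu,v)+\sum_j\bar\partial_j\K\big(u,(\partial_yf_j)v\big).\label{eq:W3}
\end{align}
\end{definition}

The last two equations say that contravariance holds up to a divergence. Hence $\int\K$ is a contravariant pairing.

\begin{theorem}\label{thm:weight}
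Let $W$ be any finite complex reflection group.

(i) For all $c$, $M$ and $N$, every contravariant pairing $\beta$ on $M\times N$ is the integral of exactly one weight $\K$.

(ii) The weight $\K_{c,\lambda}$ of $\beta_{c,\lambda}$ is holomorphic in $c\in\p$.

(iii) Let $c$ be real and $M=N$. Then $\beta$ is positive semidefinite if and only if all $\K(u,u)$ are positive measures.

(iv) There is a unique flat pairing $\Phi$ such that, for $\phi$ supported in $\h_{reg}/W$,
\begin{equation}\label{eq:density}
\K(u,v)(\phi)=\pi^{-l}\sum_{g\in W}\int_{\h_{reg}}\Psi_g(z)\,\Phi_z(g^{-1}u,v)\,\phi(z)\,dz ,
\end{equation}
with $\Psi$ as in Lemma \ref{lem:Psi}. For $\K_{c,\lambda}$, the pairing $\Phi=\Phi_{c,\lambda}$ is holomorphic in $c$, and for small $c$ the formula holds for all $\phi$.
\end{theorem}

We begin with the basic estimate. For $\tau=\sum u_i\otimes\bar v_i\in M\otimes\ov N$ write $\K(\phi\,\tau)=\sum\K(u_i,v_i)(\phi)$ and $\beta(\tau)=\sum\beta(u_i,v_i)$. Polynomials $F(\zeta,\bar\zeta')$ on $\h\times\ov\h$ act on $M\otimes\ov N$. Let $F^*(z)$ be the supremum of $|F|$ over the pairs with $d(\zeta,z),d(\zeta',z)\le(1+|z|)^{-1}$.

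\begin{lemma}\label{lem:basic}
Given a weight $\K$ and a tensor $\tau$, there are $C,m$ such that, for all $F$ and $\phi$,
$$|\K(\phi\,F\tau)|\le C\sup_z\,(1+|z|)^me^{-|z|^2}\,|\phi|_m(z)\,F^*(z).$$
\end{lemma}

\begin{proof}
Choose a homogeneous basis $h_i$ of $\C[\h]$ over $A$. Write $F=\sum F_{ij}\,h_i\otimes\bar h_j$ with $F_{ij}\in A\otimes\bar A$. By \eqref{eq:W1} it suffices to bound the derivatives of the $F_{ij}$ at $(\varpi z,\ov{\varpi z})$ by $C(1+|z|)^CF^*(z)$.

The determinant of $(wh_i)_{w,i}$ and the Jacobian of $(f_j)$ do not vanish on $\h_{reg}$. Each is therefore a constant times a product of forms $\alpha_s$. By Cramer's rule, the required derivatives arise from the translates of $F$ by boundedly many additions, multiplications by fixed polynomials, differentiations, and exact divisions by linear forms. On passing from a ball of radius $\varepsilon$ to one of radius $\varepsilon/2$, a differentiation or an exact division costs a factor $C/\varepsilon$. This follows from Cauchy's estimate and the maximum principle.
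\end{proof}

In particular, if $|F|\le(|\zeta||\zeta'|)^j$ and the derivatives of $\phi$ are bounded, then
\begin{equation}\label{eq:factorial}
|\K(\phi\,F\tau)|\le C(j+1)^Cj!\,.
\end{equation}
By summing Taylor series, the lemma extends to entire functions $F$ of exponential type.

\subsection{An Inversion Formula}

We now recover a weight from its integral. On $M\otimes\ov N$ consider the operators
$$\sX=\sum_ix_i\otimes\bar x_i,\qquad\sH=\eu\otimes1+1\otimes\bar\eu,\qquad\sC=C_1\otimes1+1\otimes\bar C_1 .$$
Let $\mathsf E$ be the real Euler vector field of $\h$, acting on functions on $X$. Apply \eqref{eq:W2} with $y=y_i$ to $(x_iu,v)$, apply \eqref{eq:W3} to $(u,x_iv)$, and sum. By \eqref{eq:euler},
\begin{equation}\label{eq:radial}
\K\big((\mathsf E\phi)\,\tau\big)=\K\big(\phi\,(2\sX-\sH-\sC)\tau\big).
\end{equation}
The solution of $t\partial_t\tau_t=(2\sX-\sH-\sC)\tau_t$ with $\tau_1=\tau$ is the series $\tau_t=\sum_{j\ge0}\tau_{t,j}$, where
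\begin{equation}\label{eq:dyson}
\tau_{t,j}=t^{-\sH}\int\Big(\frac t{t_j}\Big)^{-\sC}\sX\Big(\frac{t_j}{t_{j-1}}\Big)^{-\sC}\sX\cdots\sX\,t_1^{-\sC}\,\tau\ \prod_{i=1}^j2t_i\,dt_i
\end{equation}
and the integral is over $1\le t_1\le\dots\le t_j\le t$. Thus $\tau_{t,j}$ is a combination of finitely many fixed tensors, with polynomial coefficients bounded by
\begin{equation}\label{eq:dysonbound}
Ct^C\,\big((1-t^{-2})|\zeta||\zeta'|\big)^j/j!\,.
\end{equation}

Put $\phi_t(z)=\phi(z/t)$, where $\phi$ has bounded derivatives. By \eqref{eq:radial},
$$t\partial_t\sum_{j\le J}\K(\phi_t\tau_{t,j})=-2\K(\phi_t\sX\tau_{t,J}).$$
The right side tends to $0$ as $J\to\infty$, locally uniformly in $t$, by \eqref{eq:factorial} and \eqref{eq:dysonbound}. Hence
\begin{equation}\label{eq:amplify}
\K(\phi\,\tau)=\sum_{j\ge0}\K(\phi_t\,\tau_{t,j})\qquad(t\ge1).
\end{equation}
If $\phi$ has compact support, the same proof works for all $t>0$.

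For $\xi\in\C^l$ put $e_\xi=\exp(\xi\cdot f-\ov{\xi\cdot f})$ and $A_\xi(z)=\sum_j\xi_jf_j(z/t)$. Let $n=\lceil t^{2+1/D^2}\rceil$ and $\tau_t^{\le n}=\sum_{j\le n}\tau_{t,j}$.

\begin{proposition}\label{prop:inversion}
If $\K$ is a weight and $\beta=\int\K$, then
$$\K(e_\xi\,\tau)=\lim_{t\to\infty}\sum_{i<n}\frac1{i!}\,\beta\Big((A_\xi\otimes1-1\otimes\bar A_\xi)^i\,\tau_t^{\le n}\Big).$$
In particular, a weight is determined by its integral.
\end{proposition}

\begin{proof}
Take $\phi=e_\xi$ in \eqref{eq:amplify}. The terms with $j>n$ contribute at most $Ct^C\sum_{j>n}j^C(1-t^{-2})^j$, which tends to $0$.

In the other terms, replace $\phi_t=\exp(A_\xi-\bar A_\xi)$ by its Taylor polynomial of degree less than $n$. The exponent is purely imaginary. So the remainder and its first $m$ derivatives are at most $C^n(1+|z|/t)^{Dn}/(n-m)!$. Apply Lemma \ref{lem:basic}, using the inequalities
$$\sigma^j/j!\le2^ne^{\sigma/2}\quad(j\le n,\ \sigma\ge0),\qquad(1+|z|/t)^{Dn}e^{-|z|^2/4}\le(C\sqrt n/t)^{Dn}.$$
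The total error is at most $t^CC^nt^{n/2}/(n-m)!$, which tends to $0$ because $n\ge t^2$.

Finally, a tempered distribution is determined by its Fourier transform.
\end{proof}

One consequence will be used repeatedly. If $\beta$ vanishes on $M'\times N$ for a submodule $M'$, then so does $\K$. Weights therefore descend to quotients together with their integrals.

\subsection{Positivity}

\begin{proof}[Proof of Theorem \ref{thm:weight}(iii)]
One direction is clear. For the other, we pass to the quotient by the radical and assume that $\beta$ is positive definite. Take $\tau=u\otimes\bar u$. Every factor in \eqref{eq:dyson} is a sum of operators $a\otimes\bar a$. So for large $t$ the tensor $\tau_t^{\le n}$ is a finite sum of tensors $v\otimes\bar v$ with $v\in M^{\le2n}$. Proposition \ref{prop:inversion} at $\xi=0$ shows that $\sum\|v\|^2$ stays bounded.

Let $T_\xi$ be the compression of $A_\xi$ to $M^{\le10Dn}$, and put $B_\xi=T_\xi-T_\xi^*$. By \eqref{eq:euler}, the $x_i$ and $y_i$ have norm $O(\sqrt n)$ in this range of degrees. Hence $\|T_\xi\|=O(t^{1/2})$. The element $A_\eta^*$ is an invariant polynomial in the $y_i/t$. A commutator with it therefore loses one degree in $x$ and two in total degree. It follows that $\ad(A_\eta^*)^k(A_\xi)$ vanishes for $k>D$, and has norm $O(t^{-1})$ in our range for $1\le k\le D$.

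In a product of two exponentials of the operators $T$, $T^*$, $B$, the terms of order at least $n$ have total norm $O(e^{-n})$. The terms of lower order, applied to $v$, do not see the compression. Up to errors $O(e^{-n})\|v\|$ we may therefore use the relations of $H_c$. Thus $U(\theta)=e^{-\theta T_\xi^*}e^{\theta T_\xi}v$ satisfies
$$U'=(B_\xi+O(t^{-1}))\,U+O(e^{-n})\|v\|,\qquad0\le\theta\le1 .$$
As $B_\xi$ is skew-adjoint, $U(1)=e^{B_\xi}v+O(t^{-1})\|v\|$. Likewise $[B_\eta,B_\xi]e^{-\theta'B_\eta}e^{\theta B_\xi}v=O(t^{-1})\|v\|$. Duhamel's formula then gives $e^{-B_\eta}e^{B_\xi}v=e^{B_{\xi-\eta}}v+O(t^{-1})\|v\|$.

Proposition \ref{prop:inversion} now reads
$$\K(u,u)(e_{\xi-\eta})=\lim_{t\to\infty}\sum_v\beta(e^{B_\xi}v,e^{B_\eta}v).$$
The right side is a positive semidefinite kernel in $(\xi,\eta)$. By Bochner's theorem $\K(u,u)$ is a positive measure.
\end{proof}

\subsection{Existence for Small $c$}

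Consider the following system for functions $(\Psi_g)_{g\in W}$ on $\h_{reg}$:
\begin{equation}\label{eq:Psi}
\begin{aligned}
\partial_y\Psi_g&=-(gy,z)\Psi_g+\sum_sa_s\frac{\alpha_s(y)}{\alpha_s(z)}\Psi_{gs},\\
\bar\partial_y\Psi_g&=-(gz,y)\Psi_g+\sum_sa_s\frac{\ov{\alpha_s(y)}}{\ov{\alpha_s(z)}}\Psi_{sg}.
\end{aligned}
\end{equation}

This system is integrable. In the first line, the sum over $s$ is a KZ connection for the regular representation, which is flat. The commutator of $(gy,z)$ with the shift $g\mapsto gs$ is proportional to $\alpha_s(y)$, so the cross terms cancel. The second line is treated in the same way. For the mixed condition, left and right shifts commute and $\bar\partial_{y'}(gy,z)=\partial_y(gz,y')$. The two remaining commutators are $\pm\sum_sc_s\alpha_s(gy)(\alpha_s^\vee,y')\Psi_{sg}$, and they cancel.

\begin{lemma}\label{lem:Psi}
For each $c$ there is a unique solution $\Psi$ of \eqref{eq:Psi} on $\h_{reg}$ such that $G=e^{|z|^2}\Psi$ satisfies
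$$G_g(z)=\delta_{g,1}+O(\rho(z)^{-2})\qquad\text{as }\rho(z)\to\infty.$$
It is holomorphic in $c$, and $\Psi_{wgw^{-1}}(wz)=\Psi_g(z)$. Moreover $|G|\le C(1+\rho^{-C_W|c|})$. Here $C_W$ depends only on $W$, and $C$ is locally uniform in $c$.
\end{lemma}

\begin{proof}
On a ray $z=tb$ with $\rho(b)=1$ the system becomes
$$\frac{dG_g}{dt}=2t\,(b-gb,b)\,G_g+\frac1t\sum_sa_s(G_{gs}+G_{sg}).$$
The fixed space of any $g\ne1$ lies in a reflection hyperplane. So $2\re(b-gb,b)=|b-gb|^2\ge\epsilon$, with $\epsilon>0$ depending only on $W$. Put $p=G_1$ and $q=(G_g)_{g\ne1}$. Then
$$p'=t^{-1}B_1q,\qquad q'=\Lambda(t)q+t^{-1}B_2p,$$
with $B_1,B_2$ constant and $\re\Lambda(t)\ge\epsilon t/2$ for $t\ge t_0$. The propagator $U$ of $\Lambda$ satisfies $\|U(t,\sigma)\|\le e^{-\epsilon(\sigma^2-t^2)/4}$ for $\sigma\ge t\ge t_0$. Consider the equations
$$q(t)=-\int_t^\infty U(t,\sigma)B_2p(\sigma)\frac{d\sigma}\sigma,\qquad p(t)=1-\int_t^\infty B_1q(\sigma)\frac{d\sigma}\sigma .$$
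For large $t_0$ they define a contraction on bounded functions $p$ on $[t_0,\infty)$. The fixed point has $|p-1|+|q|=O(t^{-2})$, uniformly in $b$, and is holomorphic in $c$. On the other hand, a nonzero solution with $p(t_0)=0$ stays in the cone $|p|\le|q|$ and grows at least like $e^{\epsilon t^2/8}$. By a dimension count, every solution of slower growth is a multiple of the fixed point.

Extend the distinguished solution from one ray to a narrow cone, using integrability. On a nearby ray through $b'$ it is $O(e^{C|b-b'|t^2})$, by Gronwall's inequality along $[tb,tb']$. It is therefore a multiple of the distinguished solution on that ray. The multiple is $1$, since $dG_1=O(t^{-1})|q|$. So these solutions glue to a solution on $\h_{reg}$, and equivariance follows from uniqueness.

Finally $\frac d{dt}|G|\ge-C_W|c|\,t^{-1}|G|$ for all $t$. Integrating down from $t_0$ gives the last bound.
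\end{proof}

For $W=\{1,s\}$ acting on $\C$, one finds $\Psi_1\pm\Psi_s=\sqrt{2/\pi}\,|z|\,K_{c\pm1/2}(|z|^2)$, in terms of Macdonald's Bessel function.

We quote one fact from \cite[Lemma 4.4.5 and Remark 4.4.6]{SA}, valid for all complex reflection groups. There is a braid group invariant pairing on $KZ_z(\Delta_c(\lambda))\times KZ_z(\Delta_{c^\dagger}(\lambda))$ which is holomorphic in $c\in\p$ and equals the inner product of $\lambda$ at $c=0$. Let $\Phi^c$ be the corresponding flat pairing. It satisfies
\begin{equation}\label{eq:Phibound}
\|\Phi^c_z\|\le C\big(|z|+\rho(z)^{-1}\big)^{C_W|c|}.
\end{equation}
By homogeneity it is enough to check this for $|z|=1$. Fix $v_0\in\h_{reg}$. Choose $v=e^{i\vartheta}v_0$ so that every $\alpha_s(z)/\alpha_s(v)$ makes an angle at least $\pi/|S|$ with the negative real axis. Then $\rho(z+\theta v)\ge(\rho(z)+\theta)/C$ for $0\le\theta\le1$, and Gronwall's inequality along this segment gives \eqref{eq:Phibound}.

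Let $I_c(u,v)(\phi)$ be the right side of \eqref{eq:density} for $\Phi=\Phi^c$, whenever the integral converges.

\begin{proposition}\label{prop:small}
For small $c$, $I_c$ is a holomorphic family of weights, and $\int I_0=\beta_{0,\lambda}$.
\end{proposition}

\begin{proof}
The function $\rho^{-1-\eta}$ is locally integrable on $\h$ for $\eta<1$. So Lemma \ref{lem:Psi} and \eqref{eq:Phibound} give convergence and the required bounds. Equation \eqref{eq:W1} follows from the equivariance of $\Psi$ and $\Phi^c$.

Let $\phi$ be supported in $\h_{reg}/W$. In \eqref{eq:W2} put $y'=g^{-1}y$, and write
$$g^{-1}yu=\nabla_{y'}g^{-1}u+\sum_s\kappa_s\frac{\alpha_s(y')}{\alpha_s}\,sg^{-1}u .$$
The divergence term contributes $\partial_{y'}\phi$. Integrate by parts and collect the coefficient of $\Phi^c(g^{-1}u,v)$. What results is the first line of \eqref{eq:Psi} for $y'$. In \eqref{eq:W3} expand $yv$ in the same way, and move the reflections to the first argument by \eqref{eq:W1}. The coefficient $a_s$ for $c^\dagger$ is conjugate to $a_{s^{-1}}$ for $c$, so the result is the second line of \eqref{eq:Psi}.

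For general $\phi$, insert a cutoff $\chi(|\delta|^2/\varepsilon^2)$ which vanishes near $\delta=0$. Its gradient on $\h$ is $O(\rho^{-1})$ and is supported where $|\delta|=O(\varepsilon)$. The extra terms therefore vanish as $\varepsilon\to0$.

At $c=0$ we have $\Psi_g=\delta_{g,1}e^{-|z|^2}$, which gives the Fock inner product.
\end{proof}

\subsection{Analytic Continuation}

Proposition \ref{prop:inversion} rules out poles, as follows. Let $\K_t$ be a meromorphic family of weights in one variable, on modules whose structure is polynomial in $t$. Suppose that $\int\K_t$ is holomorphic. The modules are finitely generated over $A$, so the order of a pole is bounded independently of $u$ and $v$. The most singular Laurent coefficient at a pole would be a nonzero weight with integral zero. Hence $\K_t$ is holomorphic.

\begin{proof}[Proof of Theorem \ref{thm:weight}(i), (ii) and (iv)]
Uniqueness is Proposition \ref{prop:inversion}.

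\emph{Standard modules.} Let $U\subset\p$ be a ball about $0$. Let $\mathcal M$ be the set of $u\in\C[\p]\otimes\C[\h]\otimes\lambda$ such that $I_c(u,v)$ extends holomorphically to $U$ for every $v$. By Lemma \ref{lem:Psi} and \eqref{eq:Phibound}, $\mathcal M$ contains all multiples of a large power of $\delta$. It is stable under $W$ by \eqref{eq:W1}, under $\h^*$ by \eqref{eq:W3}, and then under $\h$ by \eqref{eq:W2}.

The standard module is simple over the field $\C(\p)$, because $\beta_{0,\lambda}$ is nondegenerate. So $\mathcal M$ contains $q(c)\lambda$ for some nonzero polynomial $q$. Hence $q(c)I_c$ extends to a holomorphic family of weights on $U$. Its integral is $q_1(c)\beta_{c,\lambda}$, with $q_1$ holomorphic and not identically zero.

The meromorphic family $\K_{c,\lambda}=q(c)I_c/q_1(c)$ has integral $\beta_{c,\lambda}$. It thus has no pole on any complex line not contained in $\{q_1=0\}$. By Cauchy's formula along parallel lines, it is holomorphic on $U$. As $U$ was arbitrary, this proves (ii).

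\emph{General modules.} Every module in $\Oc_c$ is a quotient of a finite sum of modules $P_c=H_c/H_c\h^k$. Since weights descend, it is enough to treat pairings on $P_c\times P_{c^\dagger}$. These are the maps $(a,a')\mapsto\ell(a'^*a)$, where $\ell$ is a functional on $H_c/((\h^*)^kH_c+H_c\h^k)$. By the PBW theorem this space does not depend on $c$. So the pairing extends to a polynomial family along the line $tc$, $t\in\C$.

The module $P_{tc}$ has a standard filtration. Two standard modules can have an extension only if their lowest $\eu$-weights differ by a nonzero integer. Over $\C(t)$ these differences lie in $\C t$, so $P_{tc}$ is a direct sum of standard modules there. The family of pairings is therefore the integral of a meromorphic family of weights, assembled from the $\K_{tc,\lambda}$. This family has no pole, and its value at $t=1$ is the required weight.

\emph{The regular locus.} In \eqref{eq:density}, the pairing $\Phi_z$ can be read off from the density of $\K$ at $\varpi(z)$. Choose $g$ with $\Psi_g(z)\ne0$. Choose a polynomial $p$ equal to $1$ at $z$ and to $0$ on the rest of $Wz$. Up to the Jacobian and the factor $\pi^{-l}$, the density of $\K(g(pu),pv)$ at $\varpi(z)$ is then
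\begin{equation}\label{eq:readoff}
\Psi_g(z)\,\Phi_z(u,v).
\end{equation}
So $\Phi$ is unique, and it is holomorphic in $c$ whenever $\K$ is. The form \eqref{eq:density} therefore survives the limits and quotients used above. For small $c$, $\K_{c,\lambda}$ is a scalar multiple of $I_c$.
\end{proof}

\section{Restriction of Contravariant Pairings}\label{sec:res}

\subsection{Statement and Wave Packets}

\begin{theorem}\label{thm:res}
Let $b\in\h$. Every contravariant pairing $\beta$ on $M\times N$ induces a contravariant pairing $\beta_b$ on $\Res_bM\times\Res_bN$, with the following properties.

(i) It is linear in $\beta$ and natural in $M$ and $N$. It is preserved by parallel transport, and $\beta_{wb}(wu,wv)=\beta_b(u,v)$.

(ii) If $\beta$ is Hermitian, or positive semidefinite, then so is $\beta_b$.

(iii) If $\beta$ is nondegenerate, then so is $\beta_b$.

\noindent In particular, the restriction of a unitary module is a unitary module with unitary monodromy. The KZ functor takes unitary modules to unitary Hecke algebra modules or to zero.
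\end{theorem}

For $b=0$ there is nothing to do, so let $b\neq0$. We will obtain $\beta_b$ by evaluating $\beta$ on wave packets centered far out on the ray through $b$.

For an entire function $F$ of exponential type, put
$$\|F\|_z=\sup_\zeta|F(\zeta)|\exp\big(-\tfrac12|\zeta|^2+\tfrac18d(\zeta,z)^2\big).$$
Fix a basis $e_i$ of a finite-dimensional generating subspace of $M$, stable under $W$ and $\eu$. For $w\in\prod_\theta M_\theta$, let $\|w\|_z$ be the infimum of $\sum\|F_i\|_z$ over the expressions $w=\sum F_ie_i$. Do the same for $N$. Theorem \ref{thm:weight} and Lemma \ref{lem:basic} give
\begin{equation}\label{eq:apriori}
|\beta(gw,w')|\le C(1+|z|)^m\,e^{-d(z,z')^2/20}\,\|w\|_z\|w'\|_{z'}\qquad(g\in W).
\end{equation}

Let $b\in V^\circ$. Let $\Gamma\subset V^\circ\cup\{0\}$ be a narrow closed convex cone which is a neighborhood of $b$ in $V$. Parallel transport identifies the modules $R_zM$, $z\in\Gamma\setminus\{0\}$, with one module $RM$. On $RM$, elements of $\h^*$ act in the centered sense, as $x-x(z)$. From now on $z\in\Gamma$ and $t=|z|\ge1$.

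Put $P_z(w)=e^{x_z-|z|^2/2}w$. Say that a family $w_z\in M$ has \emph{order $a$} if $t^\eu w_z$ stays in a finite-dimensional space and is $O(t^a)$. We have $|e^{(\zeta,z)-|z|^2/2}|=e^{|\zeta|^2/2-|\zeta-z|^2/2}$. Hence
\begin{equation}\label{eq:packet}
\|P_z(w_z)\|_z=O(t^{a-k+m})\qquad\text{if $w_z$ has order $a$ and }w_z\in\m_z^kM,
\end{equation}
where $m$ depends only on $M$. The bound is uniform in $z/t$, because the spaces $M/\m_z^kM$ form a vector bundle over $V^\circ$.

For $u\in RM$ and large $k$, choose $u_z^{[k]}\in\delta_VM$ congruent to $u_z$ modulo $\m_z^k$. On $|z|=1$ make the choice linear in $u$ and smooth in $z$, and extend it by \eqref{eq:dilation}. If $u$ has weight $\theta$, this family has order $\re\theta+1$, whatever $k$ is. It also lies in $\m_z^jM$ with $j\ge\re\theta-C$.

Write $P_z(u)=P_z(u_z^{[k]})$. By \eqref{eq:packet}, $\|P_z(u)\|_z=O(t^C)$ with an exponent independent of $u$. Changing the choices alters $P_z(u)$ by $O(t^{C(u)-k})$. We therefore suppress $k$. Estimates are understood to hold for all large $k$. The sign $\equiv$ denotes equality up to $O(t^{-K})$ for any prescribed $K$, once $k$ is large.

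\subsection{The Limiting Pairing}

For $u\in RM$, $v\in RN$ and $g\in W$, put
$$\Lambda^g(z,z';u,v)=\beta\big(gP_z(u),P_{z'}(v)\big).$$
We consider $z,z'\in\Gamma$ with $|z-z'|\le\eta t$. Here $\eta$ is so small that $|z-g^{-1}z'|\ge\eta t$ for $g\notin W'$. Let $\omega(z,z')=\exp\big((z',z)-\frac12|z|^2-\frac12|z'|^2\big)$.

\begin{proposition}\label{prop:limit}
There is a contravariant pairing $\beta_b$ on $RM\times RN$ such that
$$\Lambda^1(z,z;u,v)=\beta_b(u,v)+O(t^{-2}),\qquad\Lambda^g(z,z';u,v)=O(t^{-2})\quad(g\notin W').$$
For $u\in\Res_bM$ and $v\in\Res_bN$,
$$\Lambda^1(z,z';u,v)=\omega(z,z')\,\beta_b(u,v)+O(t^{-2}).$$
If $v$ lies in the right radical of $\beta_b$ on $RM\times RN$, then all $\Lambda^g(z,z';u,v)\equiv0$.
\end{proposition}

\begin{proof}
We use two identities. The function $e^{x_z}$ is $W'$-invariant. So for $w\in\delta_VM$, formula \eqref{eq:leibniz} gives
$$yP_z(w)=P_z\big(((y,z)+\nabla_y)w\big)+\sum_{s\notin W'}a_s\alpha_s(y)\,sP_z(w/\alpha_s).$$
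By contravariance,
\begin{multline}\label{eq:I1}
(y,z-g^{-1}z')\,\Lambda^g(u,v)\equiv\Lambda^g(u,x_{gy}v)-\Lambda^g(\nabla_yu,v)\\
-\sum_{s\notin W'}a_s\alpha_s(y)\,\Lambda^{gs}\big((\alpha_s(z)+\alpha_s)^{-1}u,v\big).
\end{multline}
The inverse is expanded as a geometric series and truncated at high order, so its coefficients are $O(t^{-1})$. A symmetric identity holds with the roles of $u$ and $v$ exchanged. Secondly, along a unit speed path in $\Gamma$,
\begin{equation}\label{eq:I2}
\frac d{d\sigma}P_z(u)\equiv P_z\big((x_{\dot z}-\nabla_{\dot z})u\big)+i\im(z,\dot z)\,P_z(u).
\end{equation}

Suppose that $\Lambda^g(z,z';u,v)=O(t^\nu)$ for all $g,u,v$. By \eqref{eq:apriori} this holds for some integer $\nu\ge0$. We improve the exponent in three steps.

First let $g\notin W'$, and take $y$ to be the unit vector along $z-g^{-1}z'$ in \eqref{eq:I1}. This gives $\Lambda^g=O(t^{\nu-1})$ for all $u,v$. A second application gives $\Lambda^g=O(t^{\nu-2})$.

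Next let $g=1$ and $z=z'$. Identity \eqref{eq:I1} and its symmetric version now say that $\Lambda^1(z,z)$ is contravariant up to $O(t^{\nu-3})$. By \eqref{eq:I2}, its derivative along a unit speed path is
$$\Lambda^1\big((x_{\dot z}-\nabla_{\dot z})u,v\big)+\Lambda^1\big(u,(x_{\dot z}-\nabla_{\dot z})v\big)+O(t^{\nu-3})=O(t^{\nu-3}).$$
If $\nu\ge1$, it follows that $\Lambda^1(z,z)=O(t^{\nu-1})$. If $\nu\le0$, then $\Lambda^1(z,z)$ converges along rays, with error $O(t^{\nu-2})$. The limit does not depend on the ray, since two rays are joined at radius $t$ by a path of length $O(t)$.

Finally let $z'=z+\sigma y$, with $y\in V$ a unit vector and $\sigma\ge0$. From \eqref{eq:I2} and \eqref{eq:I1},
\begin{multline*}
\frac d{d\sigma}\Lambda^1(u,v)=\big(-\sigma+i\im(y,z)\big)\Lambda^1(u,v)\\
+\Lambda^1(\nabla_yu,v)-\Lambda^1(u,\nabla_yv)+O(t^{\nu-3}).
\end{multline*}
The homogeneous scalar equation is solved by $\omega(z,z')$, and $\int_0^\sigma e^{-(\sigma^2-\sigma'^2)/2}d\sigma'$ is bounded. We induct on the degrees of $u$ and $v$ in $\C[V]$. This bounds $\Lambda^1(z,z';u,v)$ by finitely many values on the diagonal, plus $O(t^{\nu-3})$. If $u$ and $v$ have degree $0$, it gives $\Lambda^1(z,z')=\omega(z,z')\Lambda^1(z,z)+O(t^{\nu-3})$.

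For $g\in W'$ we have $\Lambda^g(u,v)\equiv\Lambda^1(gu,v)$. So we may lower $\nu$ until $\nu=0$, and the stated asymptotics follow. The right radical is a submodule, so the whole argument can be run with $v$ confined to it. The limit is then zero, and each round lowers $\nu$ by $2$, without end.
\end{proof}

We define the pairing of Theorem \ref{thm:res} by restricting $\beta_b$ to $\Res_bM\times\Res_bN$. By contravariance, the pairing on $RM\times RN$ is its tensor product with the Fock product of $\C[V]$. Parts (i) and (ii) of the theorem are immediate from the formula $\beta_b(u,v)=\lim\beta(P_z(u),P_z(v))$ and its independence of the ray.

\subsection{Nondegeneracy}

Let $\beta$ be nondegenerate. Let $E=\sum_\theta E_\theta$ be its inverse, where $E_\theta\in M_\theta\otimes\ov{N_{\bar\theta}}$ is the sum of the tensors $u_i\otimes\bar v_i$ over dual bases. Put
$$\mu(\zeta,z)=\max\big(0,\max_w\re(w\zeta,z)\big),\qquad\text{so that}\quad\mu(\zeta,z)\le\tfrac12|\zeta|^2+\tfrac12|z|^2-\tfrac14d(\zeta,z)^2 .$$

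\begin{lemma}\label{lem:kernel}
$E$ is a combination of finitely many fixed tensors. Its coefficients are entire functions of $(\zeta,\bar\zeta')$, bounded by $C(1+|\zeta||\zeta'|)^Ce^{\mu(\zeta,\zeta')}$.
\end{lemma}

\begin{proof}
Contravariance gives $(y_i\otimes1)E=(1\otimes\bar x_i)E$. By \eqref{eq:euler}, $((\eu+C_0)\otimes1)E_{\theta+1}=\sX E_\theta$. It suffices to treat $\sum_{j\geq0}E_{\theta+j}$ for one $\theta$ with large real part. Define polynomials $F_j$ of bidegree $(j,j)$, with values in $M_\theta\otimes\ov{N_{\bar\theta}}$, by
$$F_0=E_\theta,\qquad(j+\eu+C_0)F_j=(\zeta,\zeta')F_{j-1}.$$
Here $\eu$ acts on $M_\theta$, and $W$ acts on both $\zeta$ and $M_\theta$. Then $F_j$ represents $E_{\theta+j}$. The operator on the left has inverse of norm $O(1/j)$, so $F=\sum F_j$ is entire.

The vector $G(\sigma)=(F(\sigma w\zeta,\bar\zeta'))_{w\in W}$ satisfies
$$G'=\operatorname{diag}\big((w\zeta,\zeta')\big)G+O(\sigma^{-1})(|G|+1).$$
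It is bounded at $\sigma=(1+|\zeta||\zeta'|)^{-1}$. Gronwall's inequality from there to $\sigma=1$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}(iii)]
By symmetry it suffices to show that the right radical is zero. Suppose that it contains $v\ne0$. Take $|b|=1$ and $z=tb$. Choose a functional $\ell$ on some $N/\m_b^jN$ with $\ell(v)\ne0$, and put $\ell_t(w)=\ell(t^\eu e^{-x_z+t^2/2}w)$. By \eqref{eq:dilation},
$$\ell_t(P_z(v))=\ell(t^{\eu_b}v).$$
This is a nonzero finite combination of functions $t^\theta(\log t)^i$. We will show that it is $O(t^{-K})$ for all $K$, which is absurd.

Put $E^t=(1\otimes\bar\ell_t)E$, so that $\beta(E^t,w)=\ov{\ell_t(w)}$. By Lemma \ref{lem:kernel} and Cauchy's estimates, $E^t=\sum F_ie_i$ with
$$|F_i(\zeta)|\le Ct^C(1+|\zeta|)^Ce^{\mu(\zeta,z)-t^2/2}.$$
On a ball of radius $\eta t$ about $gz$ we have $\mu(\zeta,z)=\re(\zeta,gz)$. So $F_ie^{-x_{gz}+t^2/2}$ is $O(t^C)$ on that ball. Its Taylor polynomial of degree less than $k$ at $gz$ is then a polynomial in $\zeta/t$ with coefficients $O(t^C)$. On the ball of half the radius, the remainder is $O(t^C(|\zeta-gz|/t)^k)$. Outside these smaller balls, everything is exponentially small in the norm $\|\cdot\|_z$. We obtain families $w_{g,t}\in M$ of order $C$ such that
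$$\Big\|E^t-\sum_{g\in W/W'}gP_z(w_{g,t})\Big\|_z=O(t^{C-k}),$$
where the exponent $C$ does not depend on $k$.

Since $RM$ is dense in $\widehat M_b$, the family $w_{g,t}$ agrees modulo $\m_z^k$ with a combination of finitely many $u_z$, $u\in RM$, with polynomially bounded coefficients. By \eqref{eq:dilation} we can arrange that the difference has order $C$. Now \eqref{eq:apriori}, \eqref{eq:packet} and the last statement of Proposition \ref{prop:limit} give $\beta(E^t,P_z(v))=O(t^{C-k})$. As $k$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Comparison with the Dunkl Weight Function}

\begin{proposition}\label{prop:regular}
For $b\in\h_{reg}$, the pairing $\Phi_b$ of Theorem \ref{thm:weight}(iv) equals $\beta_b$. The support of $\K_{c,\lambda}$ is $\varpi(\Supp L_c(\lambda))$.
\end{proposition}

\begin{proof}
Let $\chi$ be a cutoff on $X$ equal to $1$ near $\varpi(b)$, and let $z=tb$. By Lemma \ref{lem:basic}, inserting $\chi_t$ into the integral for $\beta(P_z(u),P_z(v))$ changes it by an exponentially small amount.

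If $b$ is regular, we may then use \eqref{eq:density}. Only the term $g=1$, near the point $z$, is not exponentially small. By Lemma \ref{lem:Psi} it equals
$$\pi^{-l}\Phi_b(u,v)\int e^{-|\zeta-z|^2}d\zeta+o(1)=\Phi_b(u,v)+o(1).$$

The weight $\K_{c,\lambda}$ descends to the simple quotients, so its support lies in $\varpi(\Supp L_c(\lambda))$. The support is a cone, by \eqref{eq:amplify} for compactly supported $\phi$. If it misses $\varpi(b)$, the first paragraph gives $\beta_b=0$. Then $\Res_bL_c(\lambda)=0$ by Theorem \ref{thm:res}(iii).
\end{proof}

Now let $W$ be a Coxeter group, and choose the $y_i$ in the real form $\h_\R$. The elements $\mathbf e=-\frac12\sum x_i^2$, $\mathbf f=\frac12\sum y_i^2$ and $\eu$ form an $\mathfrak{sl}_2$-triple. By \cite[Theorem 4.3.1]{SA}, the Dunkl weight function is the unique tempered distribution with
$$\beta_{c,\lambda}(e^{\mathbf f}u,e^{\mathbf f}v)=\int_{\h_\R}v^\dagger K_{c,\lambda}u\,e^{-|x|^2/2}dx,$$
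and it is holomorphic in $c$.

\begin{proposition}\label{prop:coxeter}
For all $c$, we have $K_{c,\lambda}=(2\pi)^{-l/2}\Phi_{c,\lambda}$ on $\h_\R\cap\h_{reg}$.
\end{proposition}

\begin{proof}
Both sides are holomorphic in $c$, so we may take $c$ small and real. Let $0\le\theta<1$ and $\varepsilon^2=1-\theta^2$. In $SL_2$ we have
$$e^{-\theta\mathbf e}e^{\theta\mathbf f}=e^{\theta\mathbf f/\varepsilon^2}\varepsilon^{2\eu}e^{-\theta\mathbf e/\varepsilon^2}.$$
As $\mathbf f^*=-\mathbf e$, it follows that
$$\beta_{c,\lambda}(e^{\theta\mathbf f}u,e^{\theta\mathbf f}v)=\K_{c,\lambda}(\varepsilon^\eu u,\varepsilon^\eu v)\big(e^{\theta\re\sum x_i^2}\big).$$
This holds first as an identity of power series in $\theta$, and then for $\theta<1$ by analyticity.

Insert \eqref{eq:density}, and use $\Phi_z(\varepsilon^\eu u,\varepsilon^\eu v)=\varepsilon^l\Phi_{\varepsilon z}(u,v)$. Substitute $z=x/\varepsilon+ix'$ with $x,x'\in\h_\R$. The right side becomes
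$$\pi^{-l}\sum_g\iint G_g(z)\,\Phi_{x+i\varepsilon x'}(g^{-1}u,v)\,e^{-|x|^2/(1+\theta)-(1+\theta)|x'|^2}dx\,dx' .$$
Both $\rho(z)$ and $\rho(x+i\varepsilon x')$ are at least $\rho(x)$. So Lemma \ref{lem:Psi} and \eqref{eq:Phibound} justify dominated convergence as $\theta\to1$. The limit is $(2\pi)^{-l/2}\int\Phi_x(u,v)e^{-|x|^2/2}dx$.
\end{proof}

\section{Signatures and the KZ Functor}\label{sec:sign}

\subsection{Asymptotic Signatures}

\begin{theorem}\label{thm:signature}
Let $c$ be real, and let $\beta$ be a nondegenerate contravariant Hermitian form on $M\in\Oc_c$. Put $r=\dim\Supp M$. For each flat $V$ of dimension $r$, let $p_V$ and $q_V$ be the positive and negative indices of $\beta_b$, for $b\in V^\circ$. Then the positive and negative indices of $\beta$ on $M^{\le n}$ are
$$\frac{n^r}{r!}\sum_Vp_V+o(n^r)\qquad\text{and}\qquad\frac{n^r}{r!}\sum_Vq_V+o(n^r).$$
In particular, $a_{c,\lambda}=\sign(\beta_b)/\dim\Res_bL_c(\lambda)$ for $b$ generic in $\Supp L_c(\lambda)$.
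\end{theorem}

\begin{proof}
The case $r=0$ is trivial, so let $r>0$. The rank of $M$ over $\C[V]$ at the generic point of $V$ is $\dim\Res_bM$. By Theorem \ref{thm:res}(iii) this equals $p_V+q_V$. The Hilbert polynomial therefore gives
$$\dim M^{\le n}=\frac{n^r}{r!}\sum_V(p_V+q_V)+o(n^r).$$
It suffices to prove the lower bound for the positive index, since we may then apply it to $-\beta$.

Choose finitely many disjoint closed balls $B_i\subset V_i^\circ\cap\{|z|<1\}$, which fill the unit balls of the $r$-dimensional flats up to volume $\epsilon$. Over the cone on $B_i$, choose flat sections $u_{i,a}$ of $\Res M$, for $1\le a\le p_{V_i}$, that are orthonormal for $\beta_b$. Put $t=\sqrt n$, and define
$$J:\bigoplus_{i,a}L^2(tB_i)\to M^{\le n},\qquad Jf=\sum_{i,a}\int_{tB_i}f_{i,a}(z)\,P_z(u_{i,a})^{\le n}\,dz .$$
The superscript denotes projection to $M^{\le n}$. Distinct degrees are orthogonal. By \eqref{eq:factorial}, omitting the projection changes the pairing of two packets by at most
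$$t^Ce^{-(|z|^2+|z'|^2)/2}\sum_{j>n-C}j^C\frac{(|z||z'|)^j}{j!}.$$
This is exponentially small, because $|z|^2,|z'|^2\le(1-\epsilon')n$ for some $\epsilon'>0$.

We claim that
$$\beta\big(P_z(u_{i,a}),P_{z'}(u_{i',a'})\big)=\delta_{ii'}\delta_{aa'}\,\omega(z,z')+O\big(\min(t^{-2},\,t^Ce^{-d(z,z')^2/20})\big).$$
The second bound is \eqref{eq:apriori}, and it implies the first if $d(z,z')\ge\eta t$. Otherwise $|z-gz'|<\eta t$ for some $g$. For small $\eta$, compactness forces $gV_{i'}=V_i$, and the pairing is $\Lambda^g(z,gz';u_{i,a},gu_{i',a'})$. If $g$ fixes $V_i$ pointwise, then $i=i'$. If it does not, then $|z-z'|\geq\eta t$. In both cases Proposition \ref{prop:limit} gives the first bound.

By Schur's test, the error kernel defines an operator of norm $O(t^{-2}(\log t)^r)$. Hence
$$\beta(Jf,Jf)=\pi^r\sum_{i,a}\langle T_if_{i,a},f_{i,a}\rangle+o(1)\|f\|^2 ,$$
where $T_i$ is the operator on $L^2(tB_i)$ with kernel $\pi^{-r}\omega$. It is the compression of the Bargmann projection of $L^2(V_i)$, so $0\le T_i\le1$. Moreover
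$$\tr T_i=\pi^{-r}\vol(tB_i),\qquad\tr T_i^2=\pi^{-2r}\iint_{(tB_i)^2}e^{-|z-z'|^2}dz\,dz'=\tr T_i+o(n^r).$$
So $T_i$ has $\pi^{-r}n^r\vol(B_i)+o(n^r)$ eigenvalues that are at least $1/2$. For large $n$, the form $\beta(Jf,Jf)$ is positive definite on the span of the corresponding eigenvectors. The unit ball of $\C^r$ has volume $\pi^r/r!$, so letting $\epsilon\to0$ gives the lower bound.

For simple $M$ the components of the support form one $W$-orbit, and the last statement follows.
\end{proof}

\begin{corollary}
We have $a_{c,\lambda}=\pm1$ if and only if $\beta_b$ is definite at a generic point of $\Supp L_c(\lambda)$. For full support, this holds if and only if $KZ(L_c(\lambda))$ is unitary.
\end{corollary}

\begin{proof}
For full support, $KZ(L_c(\lambda))$ is irreducible \cite{GGOR}. Its invariant Hermitian forms are therefore the real multiples of $\beta_b$.
\end{proof}

\subsection{Jantzen Filtrations}

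Let $c(t)=c_0+tc_1$ be a line of real parameters on which $\beta_t=\beta_{c(t),\lambda}$ is nondegenerate for small $t\neq0$. Put $\Delta=\Delta_{c_0}(\lambda)$. Let $J^k$ be the set of polynomial families $u\in\Delta[t]$ with $\beta_t(u,v)=O(t^k)$ for all $v$. The Jantzen filtration is $\Delta^{\ge k}=\{u(0):u\in J^k\}$. Its $k$th form is $\beta^{\ge k}=\lim t^{-k}\beta_t$, whose radical is $\Delta^{\ge k+1}$ \cite[Theorem 3.2]{Vo}.

Fix $b\in\h_{reg}$. The holomorphic family $\Phi_t=\Phi_{c(t),\lambda}$, evaluated at $b$, defines in the same way a filtration and forms on $KZ_b(\Delta)=\lambda$. For Coxeter groups, Proposition \ref{prop:coxeter} shows that these are the filtration and forms of \cite[Section 6.2]{SA}, up to a positive constant.

\begin{theorem}\label{thm:jantzen}
For every finite complex reflection group and every $k$, we have
$$KZ_b(\Delta^{\ge k})=KZ_b(\Delta)^{\ge k},$$
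and the $k$th Jantzen form on the right is $(\beta^{\ge k})_b$.

The signs that \cite[Lemma 3.4.3]{SA} attaches to the full-support composition factors of $\Delta^{\ge k}/\Delta^{\ge k+1}$ are also signs for the composition factors of its image under $KZ_b$. If this subquotient has full support, its asymptotic signature is the normalized signature of its image.
\end{theorem}

\begin{proof}
Write $\K_t=\K_{c(t),\lambda}$. We first show that $\K_t=O(t^k)$ on $J^k\times\Delta[t]$. Suppose that it is $O(t^j)$ there, with $j<k$. Its coefficient of $t^j$ is then a weight on $(J^k/tJ^k)\times\Delta$ with integral zero. It vanishes by Proposition \ref{prop:inversion}, and the claim follows by induction.

Consequently, on $J^k\times J^k$ the limit of $t^{-k}\K_t(u,v)$ depends only on $u(0)$ and $v(0)$. This limit is the weight of $\beta^{\ge k}$. By \eqref{eq:readoff}, $\Phi_t(u,v)=O(t^k)$ for $u\in J^k$ and all $v$. Hence $KZ_b(\Delta^{\ge k})\subset KZ_b(\Delta)^{\ge k}$. By Proposition \ref{prop:regular}, the $k$th form of $\Phi_t$ restricts to $(\beta^{\ge k})_b$ on this subspace.

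By Theorem \ref{thm:res}, the radical of $(\beta^{\ge k})_b$ is $KZ_b(\Delta^{\ge k+1})$. So if the filtrations agree at step $k$, they agree at step $k+1$. They agree at step $0$.

The signs for a module $M$ with a nondegenerate form are defined recursively. One takes a simple submodule $L$. If the form on $L$ is nonzero, one records its sign and passes to $L^\perp$. Otherwise one records a pair of opposite signs and passes to $L^\perp/L$. The functor $KZ_b$ is exact and takes simple modules to simple modules or to zero. By Theorem \ref{thm:res} it also preserves orthogonal complements. It therefore preserves this recursion, once $KZ_b(L_c(\lambda'))$ is given the form $(\beta_{c,\lambda'})_b$ for each $\lambda'$. The last statement is a case of Theorem \ref{thm:signature}.
\end{proof}

\section{Conjectures and Further Directions}\label{sec:further}

\subsection{The Local Form of the Dunkl Weight Function}

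Let $W$ be a Coxeter group, let $c$ be real, and let $b\in\h_\R$ have stabilizer $W'$. Conjecture 6.3.1 of \cite{SA} predicts an identity
\begin{equation}\label{eq:localform}
B(x)^\dagger K_{c,\lambda}(x)B(x)=\sum_{\lambda'\in\Irr(W')}K_{c,\lambda'}(x')\otimes h_{\lambda'}
\end{equation}
near $b$. Here $B$ is analytic with $B(b)=1$, the coordinate $x'$ is transverse to the fixed space of $W'$, and $h_{\lambda'}$ is a Hermitian form on $\operatorname{Hom}_{W'}(\lambda',\lambda)$.

\begin{proposition}
No such identity holds for $W=S_3$, $c=1/2$, $\lambda$ the two-dimensional representation, and $b\ne0$ on a reflection hyperplane.
\end{proposition}

\begin{proof}
The lowest $\eu$-weights of the three standard modules are $-1/2$, $1$ and $5/2$, and the middle one belongs to $\lambda$. It differs from the others by non-integers, so $\Delta_{1/2}(\lambda)$ is simple. By Theorem \ref{thm:res}(iii) and Propositions \ref{prop:regular} and \ref{prop:coxeter}, the left side of \eqref{eq:localform} has rank $2$ at regular points near $b$.

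The restriction of $\lambda$ to $W'=\mathbb{Z}/2$ is the sum of the trivial and sign characters. For $W'$ the module $L_{1/2}(\mathrm{triv})$ is one-dimensional, so $K_{1/2,\mathrm{triv}}$ is supported at the origin. The right side therefore has rank at most $1$ at regular points.
\end{proof}

In this example $\Res_b\Delta_c(\lambda)$ is not a direct sum of standard modules, since it carries a nondegenerate form and $\Delta_{1/2}(\mathrm{triv})$ is not simple. This suggests that the right side of \eqref{eq:localform} should be replaced by the real weight of $(\Res_b\Delta_c(\lambda),\beta_b)$. We do not prove that statement.

\subsection{Modules of Proper Support}

Let $b$ be generic in $\Supp L_c(\lambda)$. Let $\epsilon_{\lambda'}$ be the sum of the signs attached to the composition factors $L_c(\lambda')$ of the finite-dimensional Hermitian module $(\Res_bL_c(\lambda),\beta_b)$. Theorem \ref{thm:signature} then reads
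$$a_{c,\lambda}=\frac{\sum_{\lambda'}\epsilon_{\lambda'}\,a_{c,\lambda'}\dim L_c(\lambda')}{\dim\Res_bL_c(\lambda)} .$$
This is the formula of \cite[Conjecture 6.3.2]{SA}, now for all complex reflection groups, with $\epsilon_{\lambda'}$ in place of $\sign(h_{\lambda'})$. The integers $\epsilon_{\lambda'}$ are always defined, whereas the forms $h_{\lambda'}$ were to be supplied by \eqref{eq:localform}. We have identified $\beta_b$ with the local data of the real distribution $K_{c,\lambda}$ only at regular points. For Coxeter groups it remains to make that identification on the smaller strata.

\end{document}
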